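# The remaining best constants in Burkholder's square function inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best constant in $\|S(f)\|_p\le C\|f\|_p$ for $2<p<\infty$, and in $\|f\|_p\le C\|S(f)\|_p$ for $1<p<2$, for arbitrary real or Hilbert space valued martingales. These are the two cases left open by Burkholder's theorem of 1988. Both constants are given by the first zero of the solution of an explicit scalar initial value problem. For $p=4$ the constant is $\sqrt{1+\sqrt2}$. We also obtain elementary bounds for all $p$ and the exact asymptotics as $p\to\infty$.

## 1. Introduction

Let $f=(f_n)_{n\ge0}$ be a martingale in a separable Hilbert space, with differences $d_0=f_0$ and $d_n=f_n-f_{n-1}$. Put
$$S_n=\Big(\sum_{k\le n}|d_k|^2\Big)^{1/2},\qquad S(f)=S_\infty,\qquad \|f\|_p=\sup_n\|f_n\|_p .$$

### Previous results

Burkholder [1] proved that $\|f\|_p$ and $\|S(f)\|_p$ are comparable for $1<p<\infty$. In [2] he showed that, with $p^*=\max\{p,p/(p-1)\}$,
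$$(p^*-1)^{-1}\|S(f)\|_p\le\|f\|_p\le(p^*-1)\|S(f)\|_p. \tag{1}$$
The left constant is best possible for $p\le2$, and the right one for $p\ge2$.

To my knowledge the best constants in the other two cases have remained unknown. See [8, Section 8.3] for background. The introduction of [10] records that the $L^p$ norm of $S$ is known only for $1<p\le2$. Besides (1), the principal known results in these two cases are as follows.

* For $p\ge2$, Garsia [6] proved $\|S(f)\|_p\le\sqrt{2p}\,\|\sup_n|f_n|\|_p$. With Doob's inequality this gives the constant $\sqrt{2p}\,p/(p-1)$, which has the right order of growth.
* At $p=1$, Osękowski [7] proved the sharp inequality $\|f\|_1\le2\|S(f)\|_1$.
* For continuous martingales (Davis [4]) and conditionally symmetric martingales (Wang [11]), the sharp inequalities are $\nu_p\|S(f)\|_p\le\|f\|_p$ for $p\ge2$ and $\|f\|_p\le\nu_p\|S(f)\|_p$ for $p\le2$. Here $\nu_p$ is the first positive zero of the solution of
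$$w''-zw'+pw=0,\qquad w(0)=1,\quad w'(0)=0. \tag{2}$$

### New results

We find the equation that replaces (2) when arbitrary jumps are allowed.

Throughout, $1<p<\infty$, $p\ne2$ and $\sigma=\operatorname{sgn}(p-2)$. The symbol $\operatorname{ext}$ means $\max$ if $p>2$ and $\min$ if $p<2$. For $D\ge z>0$ write
$$R=\sqrt{1+D^2},\qquad \zeta=\zeta(z,D)=\frac{D-z}{R}\in[0,1).$$
Since $\partial_D\zeta=(1+zD)/R^3>0$, the set $I(z)=\{D\ge z:\zeta\le z\}$ is
$$I(z)=\Big[z,\frac{2z}{1-z^2}\Big]\quad(z<1),\qquad I(z)=[z,\infty)\quad(z\ge1).$$
Consider the problem
$$-u'(z)=\operatorname*{ext}_{D\in I(z)}\frac{R^p\,u(\zeta)-u(z)}{D},\qquad u(0)=1,\qquad u'(z)=O(z)\ \text{ as }z\downarrow0. \tag{E}$$
The right side uses only the values of $u$ on $[0,z]$, so (E) is an initial value problem.

**Theorem 1.** *Problem (E) has a unique $C^1$ solution up to a first zero $z_p\in(0,\infty)$. Every Hilbert space valued martingale satisfies*
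$$\|S(f)\|_p\le z_p^{-1}\|f\|_p\qquad(2<p<\infty), \tag{3}$$
$$\|f\|_p\le z_p\,\|S(f)\|_p\qquad(1<p<2). \tag{4}$$
*Both constants are best possible, already for real martingales with $f_0=0$. The same sharp inequalities hold for real càdlàg martingales $X$, with $[X]_\infty^{1/2}$ in place of $S(f)$ and the convention $[X]_0=X_0^2$.*

**Theorem 2.**

(a) $z_4^{-1}=\sqrt{1+\sqrt2}$.

(b) *We have*
$$\sqrt{\frac p2}\le z_p^{-1}\le\sqrt{\frac{4p-3}5}\quad(p>2),\qquad \sqrt{\frac2p}\le z_p\le\Big(\frac{11-3p}{p+3}\Big)^{1/p}\quad(p<2).$$

(c) *As $p\to\infty$, $z_p^{-1}\sim y_0^{-1}\sqrt{p/2}$. Here $y_0$ is the first zero of the solution of*
$$-\varphi'(y)=\max_{y\le D\le2y}\frac{e^{D^2}\varphi(D-y)-\varphi(y)}D,\qquad\varphi(0)=1,\quad\varphi'(y)=O(y).$$

(d) *For every $p\neq2$ the constants in (3) and (4) are strictly larger than those of Davis and Wang.*

For example:

| $p$ | constant from (1) or [6] | best constant |
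|---|---|---|
| $3/2$ | $2$ | $z_{3/2}<1.278$ |
| $3$ | $2$ | $z_3^{-1}<1.342$ |
| $4$ | $3$ | $z_4^{-1}=1.5537\ldots$ |
| large | $\sim\sqrt{2p}$ | $z_p^{-1}<\sqrt{0.8\,p}$ |

Letting $p\downarrow1$ in (b) recovers Osękowski's constant $2$. I do not claim a closed form for $z_p$ when $p\ne4$. Section 2 constructs $u$ by a geometrically convergent iteration, followed for $p<2$ by an ordinary differential equation.

### Method

The guiding idea comes from Sokol's work on optimal Novikov criteria [9]. He bounds the contribution of every admissible jump by that of a single worst jump size. He then proves optimality with a compensated process that makes only this jump, stopped at a boundary tuned towards a critical value.

Here the worst jump depends on the current ratio $z=|f_n|/S_n$, and (E) selects it. The extremal martingale makes only that jump, compensates by drifting away from the origin, and stops just before the ratio reaches $z_p$.

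We combine this idea with Burkholder's method of special functions [2, 8] and with square-root stopping boundaries as in [4]. The main work is to show that the restricted family of jumps in (E) controls all jumps.

Below, $K$ denotes a finite constant that may change from line to line.

## 2. The function $u$

Write $m=-u'$, and let $Q(z,D)=(R^pu(\zeta)-u(z))/D$ be the quotient in (E). Call $D$ *optimal* at $z$ if it attains the extremum. Equation (E) says that
$$\sigma\big[u(z)+Dm(z)-R^pu(\zeta)\big]\ge0\qquad(D\in I(z)), \tag{5}$$
with equality for optimal $D$.

**Lemma 3.** *For each $b<1$, (E) has a unique $C^1$ solution on $[0,b]$. Any solution of (E) satisfies*
$$\sigma\big(1-\tfrac p2z^2-u(z)\big)\ge0. \tag{6}$$

*Proof.* For $g$ bounded and continuous on $(0,b]$, put $u_g(z)=1-\int_0^ztg(t)\,dt$. Then $u_g$ solves (E) exactly when $g=Tg$, where
$$(Tg)(z)=\operatorname*{ext}_{D\in I(z)}\frac1{zD}\Big[(R^p-1)u_g(\zeta)+\int_\zeta^ztg(t)\,dt\Big].$$
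Since $z\le D\le2z/(1-b^2)$, we have $0\le(R^p-1)/(zD)\le K$. Hence $Tg$ is bounded and continuous, and
$$|Tg-T\tilde g|(z)\le(K+z^{-2})\int_0^zt\,|g-\tilde g|(t)\,dt .$$
In the norm $\sup_ze^{-\lambda z}|g(z)|$, the Lipschitz constant of $T$ is therefore at most $K/\lambda+1/2$. Take $\lambda=4K$ and apply the contraction principle.

For (6), take $D=z$ in (5). Bernoulli's inequality gives
$$\sigma\Big(\frac{1-u}z\Big)'=\sigma\,\frac{zm+u-1}{z^2}\ge\sigma\,\frac{(1+z^2)^{p/2}-1}{z^2}\ge\sigma\,\frac p2 .$$
Now integrate from $0$. ∎

The next lemma contains the sign information on which the proof rests.

**Lemma 4.** *Let $u\in C^1[0,b]$ solve (E) and be positive on $[0,b)$. Suppose the optimal values of $D$ are bounded on $(0,b]$, which is automatic if $b<1$. Let $D=D(z)$ be the smallest optimal value, and put*
$$N=(p-1-z^2)m-pzu,\qquad\theta=\frac1{1+zD}.$$
*Then $z\le D(z)\le Kz$, the function $m$ is Lipschitz and increasing, and*
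$$m>0,\qquad\sigma N>0\qquad\text{on }(0,b]. \tag{7}$$
*Moreover, almost everywhere,*
$$m'-pu-zm=\theta DN,\qquad(p-1)m-zm'=\theta N. \tag{8}$$

*Proof.* The bound $D(z)\le Kz$ follows from the form of $I(z)$ for $z\le1/2$, and from boundedness otherwise. The function $D(z)$ is lower semicontinuous, hence measurable.

*Step 1: an optimal $D$ at $z\in(0,b)$ has $\zeta<z$.* Suppose instead that $\zeta=z$. Then $z<1$, $D=2z/(1-z^2)$, $1+zD=R$, and $m(z)=u(z)(R^p-1)/D$. In general,
$$\partial_D\big(R^pu(\zeta)\big)=pDR^{p-2}u(\zeta)-R^{p-3}(1+zD)\,m(\zeta).$$
At the point in question, with $\tau=\log R>0$, this gives
$$\begin{aligned}
D^2\,\partial_DQ&=u(z)\big[pR^{p-2}(R^2-1)-(R^p-1)(R^{p-2}+1)\big]\\
&=2R^{p-1}u(z)\big[(p-1)\sinh\tau-\sinh((p-1)\tau)\big].
\end{aligned}$$
Since $\sinh\tau/\tau$ is strictly increasing, the last expression has sign $-\sigma$. A slightly smaller $D$ therefore increases $\sigma Q$, contradicting optimality.

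*Step 2: a differential equation.* For a sufficiently large fixed $L$, the extremum in (E) may be taken over $I(z)\cap[z,L]$. The endpoints of this interval are Lipschitz in $z$, and $Q$ is $C^1$. Hence $m$ is locally Lipschitz on $(0,b]$.

Let $z\in(0,b)$ be a point where $m$ is differentiable, and put $\zeta_0=\zeta(z,D(z))$. For $t$ near $z$, define $\delta(t)\ge t$ by $\zeta(t,\delta(t))=\zeta_0$. Then $\delta(z)=D$ and $\delta'(z)=R^2/(1+zD)$. By Step 1, $\delta(t)\in I(t)$ for $t$ near $z$. By (5), the function
$$t\mapsto\sigma\big[u(t)+\delta(t)m(t)-(1+\delta(t)^2)^{p/2}u(\zeta_0)\big]$$
is nonnegative near $z$ and vanishes at $z$. Its derivative at $z$ is therefore zero. Using $R^pu(\zeta_0)=u+Dm$, we get
$$-m+Dm'+\frac{R^2m-pD(u+Dm)}{1+zD}=0 .$$
Equivalently,
$$m'=Am+\theta pu,\qquad\text{where }A=\theta\big(z+(p-1)D\big). \tag{9}$$
The function $A$ is bounded and positive, and $m(0)=0$. So $m$ is Lipschitz and increasing on $[0,b]$, and positive on $(0,b]$. Both identities in (8) are rearrangements of (9).

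*Step 3: the sign of $N$.* The definition of $N$ gives
$$(p-1-z^2)(pu+zm)=p(p-1)u+zN.$$
Together with the first identity in (8), this yields, almost everywhere,
$$N'=(p-2)zm-pu+(p-1-z^2)m'=(p-2)(pu+zm)+AN .$$
Since $N(0)=0$ and $pu+zm>0$, variation of constants gives $\sigma N>0$ on $(0,b]$. ∎

### Existence of the first zero

If $p>2$, Lemma 3 gives a first zero $z_p\le\sqrt{2/p}<1$.

Let $p<2$. On $[0,1)$ we have $u\ge1-p/2>0$ by (6), and $u$ decreases by Lemma 4. So $u$ extends continuously to $1$, with $u(1)>0$.

Since $\zeta<1$ always, for $z\ge1$ equation (E) is the ordinary differential equation
$$-u'(z)=F(z,u(z)),\qquad F(z,y)=\min_{D\ge z}\frac{R^pu(\zeta)-y}D,$$
in which $u(\zeta)$ is already known. Because $p>1$ and $u(\zeta)\ge1-p/2$, the quotient tends to infinity with $D$, locally uniformly in $(z,y)$. Thus minimizers exist and are locally bounded. The function $F$ is continuous, and it is $1$-Lipschitz in $y$. The solution therefore continues uniquely to $[1,\infty)$.

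The same growth in $D$ shows that, for $z$ near $1$ on either side, $I(z)$ may be replaced by $[z,L]$ with $L$ fixed. So $u$ is $C^1$ across $1$.

If $u$ had no zero, Lemma 4 would make $m$ positive and increasing on $(0,\infty)$, which is impossible for a positive $u$. Hence $z_p$ exists, and $z_p\ge\sqrt{2/p}>1$ by (6).

In both cases Lemma 4 applies with $b=z_p$.

## 3. The special function

From now on, redefine $u$ beyond its first zero by
$$u(z)=\kappa(z_p^p-z^p)\quad(z>z_p),\qquad\kappa=\frac{m(z_p)}{pz_p^{p-1}}>0,$$
and keep the notation $m=-u'$. The extension is $C^1$. For $x\in\mathbb R$ and $v>0$ put
$$U(x,v)=v^{p/2}u(z),\qquad z=|x|/\sqrt v .$$
Then $U$ is $C^1$, with locally Lipschitz derivatives
$$U_x=-\operatorname{sgn}(x)\,v^{(p-1)/2}m(z),\qquad2U_v=v^{(p-2)/2}\big(pu(z)+zm(z)\big). \tag{10}$$

**Lemma 5.** *The function $v\mapsto\sigma U(x,v)$ is convex, and*
$$\sigma U(x,v)\ge\sigma\kappa\big(z_p^pv^{p/2}-|x|^p\big). \tag{11}$$

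*Proof.* For $z\ge z_p$ there is equality in (11), so $\sigma U_{vv}>0$ when $z>z_p$. For $0<z<z_p$, (8) and (10) give, almost everywhere,
$$4U_{vv}=v^{(p-4)/2}\big[(p-2)(pu+zm)+z\theta N\big].$$
This has sign $\sigma$ by (7). Also $U(0,v)=v^{p/2}$. This proves convexity.

By (8), $(m/z^{p-1})'=-\theta N/z^p$ on $(0,z_p)$. So the ratio $\sigma m/z^{p-1}$ decreases there, and $\sigma m(z)\ge\sigma p\kappa z^{p-1}$. Integration from $z$ to $z_p$ gives (11). ∎

Define
$$\Delta(x,v,d)=U(x,v)+U_x(x,v)\,d-U(x+d,v+d^2).$$

**Proposition 6.** *For all $x,d\in\mathbb R$ and $v>0$, we have $\sigma\Delta(x,v,d)\ge0$.*

*Proof.* We fix the point $(w,V)=(x+d,v+d^2)$ where the jump lands and vary its starting point. For $t^2<V$ put $x=w+t$, $v=V-t^2$ and
$$G(t)=U(x,v)-tU_x(x,v).$$
Then $\Delta(x,v,-t)=G(t)-G(0)$.

The function $G$ is locally Lipschitz. Outside finitely many points, $t\mapsto z=|x|/\sqrt v$ is smooth with nonzero derivative. So the chain rule applies for almost every $t$ and gives
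$$G'(t)=-t(U_{xx}+2U_v)+2t^2U_{xv}.$$
By (8) and (10),
$$G'(t)=v^{(p-3)/2}\,\theta N\,t\,\big(D(z)\sqrt v-t\operatorname{sgn}x\big)\qquad(0<z<z_p). \tag{12}$$
In the other region,
$$G'(t)=p\kappa\,v^{(p-2)/2}\,t\,\big((p-1)z^{p-2}-z_p^p\big)\qquad(z>z_p).$$
At $z=z_p$, (7) says that $\sigma(p-1-z_p^2)>0$. Also $\sigma z^{p-2}$ increases with $z$. Therefore
$$\sigma tG'(t)\ge0\qquad\text{when }z>z_p. \tag{13}$$

By symmetry and homogeneity we may take $V=1$ and $w=-\eta$ with $\eta\ge0$. We must prove $\sigma G(t)\ge\sigma G(0)$ for $|t|<1$.

*The range $t\le\eta$.* Here $x\le0$. If $0<z<z_p$, the last factor in (12) is $D(z)\sqrt v+t$. This is at least $|x|+t=\eta\ge0$, because $D(z)\ge z$. Together with (13), this shows $\sigma tG'(t)\ge0$ almost everywhere in the range, which proves the claim there.

*The range $\eta<t<1$.* Here $x>0$, and $z$ increases from $0$ to $\infty$ with $t$. The normalized jump $\widetilde D=t/\sqrt v$ satisfies $\widetilde D\ge z$ and $\zeta(z,\widetilde D)=\eta$. There are four cases.

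1. If $\eta\le z\le z_p$, then $\widetilde D\in I(z)$, and the claim is (5) multiplied by $v^{p/2}$.
2. If $z=z_p<\eta$, then $z_p<1$, so $\sigma=1$. In this case $G(t)=tv^{(p-1)/2}m(z_p)>0>u(\eta)=G(0)$.
3. Where $z>z_p$, the function $\sigma G$ is nondecreasing by (13). The claim follows from its validity at $z=z_p$, which is case 1 or 2.
4. Where $z<\min(\eta,z_p)$, we have $\zeta(z,\widetilde D)=\eta>z\ge\zeta(z,D(z))$, so $\widetilde D>D(z)$. By (12), $\sigma G$ is nonincreasing there. The claim follows from its validity at $z=\min(\eta,z_p)$, which is again case 1 or 2. ∎

Now let $H$ be a Hilbert space, regarded as real. For $x\in H$ put $U(x,v)=U(|x|,v)$. Its gradient in $x$ is $\nabla U(x,v)=U_x(|x|,v)\,x/|x|$, with $\nabla U(0,v)=0$.

**Corollary 7.** *For $x,d\in H$ and $v>0$,*
$$\sigma U(x+d,v+|d|^2)\le\sigma\big[U(x,v)+\langle\nabla U(x,v),d\rangle\big]. \tag{14}$$

*Proof.* The case $x=0$ is contained in Proposition 6. Otherwise fix $v$, $r=|x|$ and $r'=|x+d|$. Then $s=|d|^2$ lies in $[(r'-r)^2,(r'+r)^2]$, and $\langle x,d\rangle=(r'^2-r^2-s)/2$. The right side of (14) is affine in $s$, and the left side is convex in $s$ by Lemma 5. At the two endpoints $x$ and $d$ are collinear, so Proposition 6 applies. ∎

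## 4. Proof of the inequalities

We may assume that the right side of (3) or (4) is finite. Then every $d_n$ is in $L^p$. Fix $\varepsilon>0$ and put $V_n=\varepsilon+S_n^2$. The bounds
$$|U|\le K\big(|x|^p+v^{p/2}\big),\qquad|\nabla U|\le K\big(|x|^{p-1}+v^{(p-1)/2}\big)$$
make all terms below integrable.

By (14) and the martingale property, $\sigma\mathbb EU(f_n,V_n)$ is nonincreasing in $n$. By (14) at $x=0$, we also have $\sigma U(f_0,V_0)\le\sigma\varepsilon^{p/2}$. Hence (11) gives
$$\sigma\kappa\big(z_p^p\,\mathbb EV_n^{p/2}-\mathbb E|f_n|^p\big)\le\sigma\varepsilon^{p/2}.$$
Let $\varepsilon\downarrow0$ and then $n\to\infty$. This proves (3) and (4).

For a real càdlàg martingale $X$, we may assume that $X$ is bounded in $L^p$. When $p<2$, this follows from finiteness of the right side by the Burkholder–Davis–Gundy inequality. Sample $X$ along partitions of $[0,t]$ with mesh tending to zero. The resulting square functions converge in probability to $[X]_t^{1/2}$.

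Their $p$-th powers are uniformly integrable. To see this, split $X_t$ into a bounded variable and one of small $L^p$ norm, and apply (1) to the two associated martingales with exponents $2p$ and $p$ respectively. So the square functions converge in $L^p$, and the inequalities pass to the limit. Finally let $t\to\infty$.

## 5. Sharpness

Discrete martingales embed in continuous time, so it suffices to treat discrete time. In this section $K$ depends only on $p$.

Fix $b\in(0,z_p)$, put $b'=(b+z_p)/2$, and let $0<h<\min(1,b'-b)$. We construct a real martingale with $f_0=0$. Write
$$V_n=1+S_n^2,\qquad Z_n=|f_n|/\sqrt{V_n},\qquad U_n=U(f_n,V_n).$$
If $Z_n\ge b$, the martingale stops. If $Z_n=z<b$, put $D=D(z)$ when $z\ge h$, and $D=h$ when $z<h$. Then set
$$d_{n+1}=\operatorname{sgn}(f_n)\sqrt{V_n}\;\xi,$$
with the convention $\operatorname{sgn}0=1$. Conditionally on the past, $\xi$ has the law
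$$\mathbb P(\xi=h)=\frac D{D+h},\qquad\mathbb P(\xi=-D)=\frac h{D+h}.$$
Thus $\mathbb E\xi=0$, $\mathbb E\xi^2=hD$ and $h\le|\xi|\le K$.

An optimal jump does not increase $Z_n$, and a step $\xi=\pm h$ increases it by at most $h$. So $Z_n\le b'$ for all $n$.

**The process $U_n$ is almost a martingale.** For $z<b$ and $d=\pm h$, apply (12) with $(w,V)=(z+d,1+h^2)$. For $t$ between $0$ and $-d$ we have $1\le v\le2$ and $|x|\le z+h<z_p$. Since $N$ is bounded and $D(y)\le Ky$, integration gives
$$|\Delta(z,1,\pm h)|\le Kh^2(z+h).$$
If $z\ge h$, then $\Delta(z,1,-D)=0$ by optimality, and $z\le D$. If $z<h$, then $D=h$. In either case
$$|\mathbb E\Delta(z,1,\xi)|\le Kh^2D=Kh\,\mathbb E\xi^2 .$$
Since $\xi$ is bounded, $\xi^2\le K\big((1+\xi^2)^{p/2}-1\big)$. By homogeneity,
$$|\mathbb EU_{n+1}-\mathbb EU_n|\le Kh\,\mathbb E\big(V_{n+1}^{p/2}-V_n^{p/2}\big).$$
Summing and using $U_0=1$, we obtain
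$$|\mathbb EU_n-1|\le Kh\,\mathbb EV_n^{p/2}. \tag{15}$$

**Passage to the critical boundary.** Choose $h$ so small that $Kh\le u(b')/2$ in (15). Since $U_n\ge u(b')V_n^{p/2}$, it follows that $\mathbb EV_n^{p/2}\le2/u(b')$. So $V_\infty^{p/2}$ is integrable.

Every step before stopping multiplies $V_n$ by at least $1+h^2$. Hence the martingale stops almost surely. It is dominated by $z_p\sqrt{V_\infty}\in L^p$, so $\|f\|_p=\|f_\infty\|_p$. Moreover,
$$b\sqrt{V_\infty}\le|f_\infty|\le z_p\sqrt{V_\infty},\qquad\sqrt{V_\infty}-1\le S(f)\le\sqrt{V_\infty}. \tag{16}$$
Dominated convergence in (15) gives
$$1\le\big(u(b)+Kh\big)\,\mathbb EV_\infty^{p/2}\le2u(b)\,\mathbb EV_\infty^{p/2}.$$
Now let $b\uparrow z_p$. Then $u(b)\to0$, so $\|\sqrt{V_\infty}\|_p\to\infty$. By (16),
$$\frac{\|f\|_p}{\|S(f)\|_p}\longrightarrow z_p .$$
This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

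### (a) The case $p=4$

The polynomial $\Phi(x,v)=v^2-2vx^2-x^4$ satisfies the identity
$$\Phi(x,v)+\Phi_x(x,v)\,d-\Phi(x+d,v+d^2)=2d^2(2x+d)^2 .$$
Hence $u(z)=1-2z^2-z^4$ satisfies (5), with equality at $D=2z\in I(z)$. So it solves (E), and $z_4^2=\sqrt2-1$. This proves (a).

The optimal jump in this case is the reflection $x\mapsto-x$, as in the parabolic Azéma martingale of Émery [5].

### (b) Elementary bounds

The lower bounds were proved in Section 2. For the upper bounds, regard $\rho=pzu/m$ as a function of $s=z^2\in(0,z_p^2]$. By (9), $\rho\to1$ as $s\to0$. By (8), almost everywhere,
$$2s\rho'=\Psi(s,\rho),\qquad\Psi(s,r)=-ps-(p-2)r+\theta r(p-1-s-r).$$
For $s<1$, the condition $D\in I(z)$ gives $\theta\ge(1-s)/(1+s)$.

Put $a=(p-2)/5>-1/5$ and
$$P=1-(1+4a)s,\qquad W=1+as,\qquad B=5+5(1+a)s-s^2,\qquad\rho_0=P/W .$$
We work on $0<s<s_*:=\min\{1,\,(1+4a)^{-1},\,z_p^2\}$, where $P$, $W$ and $B$ are positive. One checks that
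$$\rho_0'=-\frac{1+5a}{W^2},\qquad p-1-s-\rho_0=\frac{aB}W .$$
The residual $\mathcal R=\Psi(s,\rho_0)-2s\rho_0'$ therefore satisfies
$$\begin{aligned}
\frac{W^2\mathcal R}a&=5s-(2+5a)s^2(2+as)+P(\theta B-5W)\\
&\ge\frac{(1+5a)\,s^3\,\big(3+7a-(1+a)s\big)}{1+s}\ \ge\ 0 .
\end{aligned}$$
The second line is obtained by replacing $\theta$ with $(1-s)/(1+s)$ and expanding. Thus $\sigma\mathcal R\ge0$.

The difference $Y=\rho-\rho_0$ satisfies
$$2sY'=cY+\mathcal R,\qquad c=-(p-2)+\theta(p-1-s-\rho-\rho_0).$$
Let $\mu>0$ solve $2s\mu'=-c\mu$. Since $c\to-1$ as $s\to0$, we have $\mu Y\to0$ as $s\to0$. Also $\sigma(\mu Y)'=\sigma\mu\mathcal R/(2s)\ge0$. Therefore
$$\sigma(\rho-\rho_0)\ge0\qquad\text{on }(0,s_*].$$

Let $p>2$. If $z_p^2<(1+4a)^{-1}$, then $0=\rho(z_p^2)\ge\rho_0(z_p^2)>0$, a contradiction. Hence $z_p^{-2}\le1+4a=(4p-3)/5$.

Let $p<2$. Then $s_*=1$, so $\rho(1)\le\rho_0(1)=4(2-p)/(p+3)$. By the proof of Lemma 5, $m/z^{p-1}$ is increasing. Hence
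$$u(1)=\int_1^{z_p}m(z)\,dz\ge m(1)\,\frac{z_p^p-1}p .$$
This gives $z_p^p\le1+\rho(1)\le(11-3p)/(p+3)$.

### (c) Asymptotics

Let $\varepsilon=2/p\le1/2$. For $0\le y\le1$ put $\varphi_\varepsilon(y)=u(\sqrt\varepsilon\,y)$, where $u$ is the solution from Lemma 3, before its redefinition in Section 3. Then
$$-\varphi_\varepsilon'(y)=\max_{y\le D\le2y/(1-\varepsilon y^2)}\frac1D\Big[(1+\varepsilon D^2)^{1/\varepsilon}\,\varphi_\varepsilon\Big(\frac{D-y}{\sqrt{1+\varepsilon D^2}}\Big)-\varphi_\varepsilon(y)\Big].$$
At $\varepsilon=0$ this becomes the equation in (c).

Substitute $D=y\delta$, where $1\le\delta\le2/(1-\varepsilon y^2)\le4$, and put $\eta=(\delta-1)/\sqrt{1+\varepsilon y^2\delta^2}$. The fixed point map of Lemma 3 becomes
$$(T_\varepsilon g)(y)=\max_\delta\Big[\frac{(1+\varepsilon y^2\delta^2)^{1/\varepsilon}-1}{y^2\delta}\,u_g(y\eta)+\frac1\delta\int_\eta^1t\,g(yt)\,dt\Big].$$
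The estimate in Lemma 3 makes these maps $3/4$-contractions in a single norm, for all $\varepsilon\in[0,1/2]$. For fixed bounded continuous $g$, the formula shows that $T_\varepsilon g\to T_0g$ uniformly. Hence the limit equation has a unique solution $\varphi$, and $\varphi_\varepsilon\to\varphi$ uniformly on $[0,1]$.

The first zero $y_\varepsilon=z_p\sqrt{p/2}$ of $\varphi_\varepsilon$ lies in $[\sqrt{5/8},1]$ by (b). By Lemma 4, $\varphi_\varepsilon$ is concave on $[0,y_\varepsilon]$, so $\varphi_\varepsilon(y)\ge1-y/y_\varepsilon$ there. Every limit point of $y_\varepsilon$ is therefore a zero of $\varphi$ before which $\varphi$ is positive. Thus $y_\varepsilon\to y_0$.

### (d) Comparison with continuous martingales

Let $w$ solve (2). By (8),
$$\big(e^{-z^2/2}(u'w-uw')\big)'=-e^{-z^2/2}\,w\,\theta DN\qquad\text{almost everywhere on }(0,z_p).$$
So $\sigma(u'w-uw')<0$ at the point $\min(z_p,\nu_p)$.

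If $p>2$ and $\nu_p\le z_p$, this contradicts $-u(\nu_p)w'(\nu_p)\ge0$. If $p<2$ and $z_p\le\nu_p$, it contradicts $u'(z_p)w(z_p)\le0$. Hence $z_p<\nu_p$ for $p>2$, and $z_p>\nu_p$ for $p<2$. ∎

**Remark.** At $p=1$, the ratio-preserving jump $D=2z/(1-z^2)$ turns the relation $m=Q(z,D)$ into $u'=-zu$, with solution $e^{-z^2/2}$. An exponential function of this kind also underlies Cox's sharp weak type constant $\sqrt e$ for the square function [3]. This observation is not used in the proofs.
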